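\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=0.8in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Op}{\mathcal{O}_\prec}
\newcommand{\sD}{\sigma_{\mathrm{D}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\begin{document}

\title{Weak localization for the two-dimensional Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

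\begin{abstract}
We prove the weak localization law, predicted in 1979, for the Anderson model on $\mathbb{Z}^2$ with a Gaussian potential of small strength $\lambda$.
At a bulk energy and spectral resolution $\eta$, the conductivity equals a constant of order $\lambda^{-2}$, minus $\frac{1}{2\pi}\log\frac1\eta$, up to an additive error that vanishes with $\lambda$.
This holds for $\lambda^K\le\eta\le\lambda^{4+\kappa}$, with $K$ arbitrarily large and $\kappa$ arbitrarily small.
The proof removes the self-interactions of the resolvent by a Wick renormalization, so that its second moments obey equations with a gain term only.
One self-interaction survives, and its variance is the logarithmic correction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\emph{Weak localization} is the loss of conductivity that a disordered metal suffers through the interference of a wave with its own time reverse.
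Classical transport theory ignores this effect and gives Drude's formula.
The relevant terms of the perturbation series, the \emph{maximally crossed diagrams}, were found by Langer and Neal \cite{LN}.
In 1979, Abrahams, Anderson, Licciardello and Ramakrishnan \cite{AALR} and Gor'kov, Larkin and Khmel'nitskii \cite{GLK} predicted that the correction is logarithmically divergent in two dimensions.
For spinless particles observed during a time of order $1/\eta$, and in units of $e^2/h$, the prediction reads
\begin{equation}\tag{WL}\label{eq:WL}
\sigma\approx\sigma^*-\frac1{2\pi}\log\frac1\eta .
\end{equation}
The coefficient depends neither on the energy nor on the disorder.
This law is the basis of the scaling theory of localization in two dimensions. See \cite{Berg} for the experiments.

In this paper we derive \eqref{eq:WL} from the Anderson Hamiltonian at weak disorder.
The argument has a parallel in the work of Hani, Shatah and Zhu \cite{HSZ} on wave turbulence: after Wick ordering has removed the self-interactions of a wave, its correlations close on a kinetic equation with no loss term.
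The results are Theorems~\ref{thm:main} and~\ref{thm:msd}, and Table~\ref{tab:regimes} places them among the various regimes.

\subsection{Anderson model}

On $\ell^2(\mathbb{Z}^2)$, consider
\[
H=H_0+\lambda\mathfrak{g},\qquad (H_0f)_x=\sum_{|y-x|=1}f_y,
\]
where $\mathfrak g$ is multiplication by independent standard real Gaussians.
The symbol of $H_0$ is $e(k)=2\cos k_1+2\cos k_2$, with critical values $0$ and $\pm4$.
We fix a compact set $I\subset(-4,4)\setminus\{0\}$ of energies.
The measure on the momentum torus $\mathbb{T}^2$ is normalized to have mass one.

\subsubsection{Conductivity}

Let $v=i[H_0,x_1]$ be the velocity in the first direction.
For a translation covariant random operator $A$, let $\tau(A)=\E A_{00}$ be its trace per unit volume.
For $z=E+i\eta$ and $G=(H-z)^{-1}$, the \emph{Kubo--Greenwood conductivity} is
\begin{equation}\label{eq:sigma}
\sigma_\lambda(z)=2\tau(v\,\Im G\,v\,\Im G)=2\eta^2\sum_{x}x_1^2\,\E|G_{0x}|^2 .
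\end{equation}
The two expressions agree because $\Im G=\eta GG^*$ and $GvG=i[x_1,G]$.
The free density of states and the Drude coefficient are
\[
\varrho(E)=\int\delta(e(k)-E)\diff k,\qquad
\sD(E)=\frac1{\varrho(E)}\int(\partial_1e(k))^2\,\delta(e(k)-E)\diff k .
\]

\subsubsection{Scaling regimes}

The \emph{kinetic regime} $\eta\sim\lambda^2$ is described by a linear Boltzmann equation, as first shown for continuum models by Spohn \cite{Sp77} and Erd\H{o}s and Yau \cite{EY}.
The \emph{diffusive regime} $\eta\ll\lambda^2$ was reached in dimension three by Erd\H{o}s, Salmhofer and Yau \cite{ESY}.
On $\mathbb{Z}^2$, Black, Drogin and Hern\'andez \cite{BDH} proved diffusion down to $\eta=\lambda^{2+c}$ for $c<2/13$.
They point out that their approach cannot pass the time $\lambda^{-4}$, where crossing diagrams start to matter.
For random band matrices much longer times are accessible, see \cite{YY,DYYY,LY}, and the block Anderson model at weak disorder is treated in \cite{Fu}.

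These works describe the leading order of transport.
In \eqref{eq:WL} the constant $\sigma^*$ is of order $\lambda^{-2}$, so the law concerns a relative correction of order $\lambda^2$ on each dyadic scale.
Related interference effects are discussed by Spohn \cite{Sp07}, who sums the maximally crossed diagrams in the kinetic limit, and by Erd\H{o}s and Knowles \cite{EK}, who prove the Altshuler--Shklovskii formulas for the eigenvalues of band matrices.
At the opposite end $\eta\to0$, a recent preprint \cite{OAI} announces pure point spectrum on $\mathbb{Z}^2$ for uniformly distributed potentials, which is a qualitative statement.
We know of no earlier proof of \eqref{eq:WL} for the Anderson model.

\subsection{Weak localization}

Our first result is the following.

\begin{theorem}\label{thm:main}
There is a function $\sigma^*_\lambda(E)$ with the following property.
Let $\kappa\in(0,1]$ and $K\ge5$, and let $\lambda$ be sufficiently small in terms of $I,\kappa,K$.
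Then for all $E\in I$ and $\lambda^K\le\eta\le\lambda^{4+\kappa}$,
\begin{align}
\Bigl|\sigma_\lambda(E+i\eta)-\sigma^*_\lambda(E)+\frac1{2\pi}\log\frac1\eta\Bigr|&\le\lambda^{\kappa/3},\label{eq:main}\\
\Bigl|\eta\,\partial_\eta\sigma_\lambda(E+i\eta)-\frac1{2\pi}\Bigr|&\le\lambda^{\kappa/3}.\label{eq:beta}
\end{align}
Moreover $\sigma_\lambda^*(E)=\lambda^{-2}\sD(E)+\mathcal{O}(\lambda^{-1-\epsilon})$ for every $\epsilon>0$.
\end{theorem}

In particular, the conductivity strictly decreases as the observation time grows through this range.
In terms of the diffusion length $R\propto\eta^{-1/2}$, the estimate \eqref{eq:beta} says that
\[
\frac{\diff\log\sigma}{\diff\log R}=-\frac{1+o(1)}{\pi\sigma},
\]
which is the first term of the $\beta$-function of \cite{AALR}.

The exponent $4$ is natural.
Drude's formula at resolution $\eta$ is $\sD/(\lambda^2+\eta/(\pi\varrho))$, and its variation with $\eta$ exceeds the logarithm when $\eta\ge\lambda^{4-\epsilon}$.
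The theorem does not reach the scale $\log(1/\eta)\sim\lambda^{-2}$, where the correction should become comparable to the main term.
The proof also uses that the potential is Gaussian.

\begin{table}[htb]
\begin{tabular}{|c|c|c|c|}
\hline
Resolution & $\eta\sim\lambda^2$ & $\lambda^{2+c}\le\eta\ll\lambda^2$ & $\lambda^K\le\eta\le\lambda^{4+\kappa}$\\ \hline
Effective law & Boltzmann equation & Diffusion & \eqref{eq:WL}\\ \hline
Reference & \cite{Sp77,EY} & \cite{ESY,BDH} & Theorem~\ref{thm:main}\\ \hline
\end{tabular}
\caption{Regimes of transport at weak disorder}\label{tab:regimes}
\end{table}

The correction is also visible in the dynamics.
Let $\Delta_t=\int_0^te^{isH}ve^{-isH}\diff s$ be the displacement in the first direction.
For an energy cutoff $f$, define the time averaged mean square displacement
\[
\mathcal{M}_f(\mathsf T)=\frac1{\mathsf T}\int_0^\infty e^{-t/\mathsf T}\,\tau\bigl(f(H)\Delta_t^2\bigr)\diff t .
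\]

\begin{theorem}\label{thm:msd}
Let $f\in C_c^\infty((-4,4)\setminus\{0\})$, $\kappa\in(0,1]$ and $K\ge5$.
As $\lambda\to0$, uniformly for $\lambda^{-4-\kappa}\le\mathsf T\le\lambda^{-K}$,
\[
\frac{\mathcal M_f(\mathsf T)}{\mathsf T}=\frac1\pi\int f\sigma_\lambda^*\diff E-\frac{\log(2\mathsf T)}{2\pi^2}\int f\diff E+\mathcal{O}(\lambda^{\kappa/3}).
\]
\end{theorem}

\subsection{Wick renormalization}

In \cite{HSZ}, products of Gaussians are replaced by Wick products.
No factor is then paired with itself, the leading pairings (the \emph{regular couples}) reproduce themselves, and only the gain term of the kinetic equation remains.
There this procedure defines a new model.
Here we renormalize within the original model and keep what is left behind. No estimate of \cite{HSZ} is used.

We build the potential from Brownian motions $V_t$, $0\le t\le\lambda^2$, and move the spectral parameter with a constant velocity $-m$.
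It\^o's formula gives
\begin{equation}\label{eq:flow}
\diff G=-G\diff V\,G+GDG\diff t,\qquad D_x=G_{xx}-m .
\end{equation}
The It\^o differential is a Wick product with white noise (see \cite{Jan}), and $D$ is the self-interaction that remains after subtracting the counterterm $m$.
If $D$ is neglected, the matrix $T_{xy}=|G_{xy}|^2$ has the drift $T^2$, a pure gain term.

The conductivity involves the product $GvG^*$, which has a self-interaction of its own, $\beta_x=(GvG^*)_{xx}$.
Its mean vanishes, so no deterministic counterterm removes it.
We shall prove that
\[
\frac{\diff\sigma}{\diff t}\approx-\E\beta_0^2\approx-\frac1{2\pi}\frac{\diff}{\diff t}\log\frac1{\Im z_t},
\]
where $z_t$ is the moving spectral parameter.
The first relation gives the sign of the effect.
The second follows from two more uses of the gain-only structure.

Several tools come from elsewhere.
Resolvent flows along characteristics are due in this form to von Soosten and Warzel \cite{vSW}, and were applied to products of resolvents of band matrices by Dubova and Yang \cite{DY} and Yau and Yin \cite{YY}.
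The use of $\ell^4$ norms to control recollisions in the Anderson model is from \cite{BDH}.

\subsection*{Organization of the paper}

In \S\ref{sec:free} we estimate the free resolvent and solve the gain-only equation.
In \S\ref{sec:flow} we set up the flow.
In \S\ref{sec:diff} we prove the diffusive a priori bounds that serve as input.
In \S\ref{sec:chains} we extend them to products of resolvents and velocities.
In \S\ref{sec:eff} we compute the correction and prove the theorems.
A list of symbols follows.

\section{Oscillatory integrals}\label{sec:free}

This section contains the deterministic part of the argument.

\subsection{Parameters}

Until \S\ref{sec:proofs}, we take $z=E+i\eta$ with $E\in I$ and $\lambda^K\le\eta\le\lambda^2$.
All estimates are uniform in these parameters.

The function $m_0(\zeta)=\int(e(k)-\zeta)^{-1}\diff k$ is smooth up to the real axis near $I$, and $\Im m_0(E+i0)=\pi\varrho(E)>0$.
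By the contraction principle, the equation $m=m_0(z+\lambda^2m)$ has a solution $m=m_0(E+i0)+\mathcal{O}(\lambda^2)$, which is uniformly Lipschitz in $z$.
For $0\le t\le\lambda^2$, set
\[
z_t=z+(\lambda^2-t)m,\qquad \eta_t=\Im z_t,\qquad \mu_t=\frac{\Im m}{\eta_t},\qquad R_t=\frac{\mu_t^{1/2}}{\lambda},\qquad \nu_t=\lambda^{1/2}+\frac{R_0}{R_t}.
\]
We often omit the subscript $t$.
Note that $\mu_0\sim R_0\sim\lambda^{-2}$, that $1/\mu_t=1/\mu_0-t$, and that $\partial_t\mu=\mu^2$.

We write $X\prec X'$, or $X=\Op(X')$, if for all $\epsilon,N>0$ and small $\lambda$ we have $|X|\le\lambda^{-\epsilon}X'+\lambda^N$ with probability at least $1-\lambda^N$.
We call $X$ \emph{negligible} if $X\prec0$.
A kernel at time $t$ has \emph{short range} if, for every $\epsilon>0$, its entries with $|x-y|\ge\lambda^{-\epsilon}R_t$ are negligible.
Time integrals will be estimated by
\[
\int_0^t\mu_s\diff s\prec1,\qquad \int_0^t\mu_s^{1+\gamma}\diff s\lesssim\mu_t^\gamma\quad(\gamma>0),\qquad \int_0^t\nu_s\mu_s^2\diff s\lesssim\nu_t\mu_t .
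\]

By the Combes--Thomas estimate \cite{AW}, for any real potential and $0<\Im\zeta\le1$, the resolvent entries at $\zeta$ are $\mathcal{O}((\Im\zeta)^{-1}e^{-c\Im\zeta|x-y|})$.
We may therefore replace $\mathbb{Z}^2$ by the torus $\Lambda=(\mathbb{Z}/L\mathbb{Z})^2$ with $L=\lceil\lambda^{-2K}\rceil$.
This changes $\sigma_\lambda$ and the free kernels by exponentially small amounts, which we do not display.
Averages over the dual lattice are also written $\int\diff q$.

For a matrix $A$, let $\|A\|$ be its operator norm, and let $|A|_p$ be the largest $\ell^p$ norm of a row or column.
The entrywise product is $A\circ B$.
A function on $\Lambda$ is a diagonal matrix when it stands between two matrices or in a commutator, and a vector when it ends a product.

\subsection{Free resolvent}

Let $M=(H_0-z_0)^{-1}$, with symbol $M(k)$.
Let $\Theta_0=M\circ\overline M$, with symbol $\theta_0(q)$, and let $\omega(q)=\min\{1,R_0|q|\}$.

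\begin{lemma}\label{lem:free}
\begin{enumerate}
\item If $b$ is a fixed trigonometric polynomial and $i+i'=j+1\ge1$, then the kernel with symbol $bM^i\overline M{}^{i'}$ has $\ell^4$ norm $\prec\lambda^{-2j}$.
\item We have $\|M\circ M\|\prec\lambda^{-1}$.
\item We have $\theta_0(0)=\mu_0$ and $\mu_0-\theta_0(q)\sim\mu_0\,\omega(q)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $E'$ near $I$, the level set $\Sigma_{E'}=\{e=E'\}$ is a centrally symmetric closed curve.
Its curvature is a nonzero multiple of $(\cos k_1+\cos k_2)(1-\cos k_1\cos k_2)$, so it is strictly convex.
By stationary phase, smooth densities on $\Sigma_{E'}$ have Fourier transforms $\mathcal{O}(\langle x\rangle^{-1/2})$, where $\langle x\rangle=1+|x|$.
Away from $\Sigma_E$ the symbol in (1) is uniformly smooth.
The coarea formula thus bounds the kernel by $\Op(\lambda^{-2j}\langle x\rangle^{-1/2})$, and (1) follows.

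The symbol of $M\circ M$ is $\int M(k)M(k+q)\diff k$.
We have
\[
M(k)M(k+q)=\int_0^1\bigl(se(k)+(1-s)e(k+q)-z_0\bigr)^{-2}\diff s .
\]
If $|q|\le q_0$ with $q_0$ small, then $se(\cdot)+(1-s)e(\cdot+q)$ has no critical value near $I$, and the symbol is $\mathcal{O}(1)$.
If $|q|\ge q_0$, consider $\varphi(k)=e(k+q)-E$ on $\Sigma_E$.
Where $\varphi=\varphi'=0$, the point $k+q$ is the antipode of $k$ on $\Sigma_E$.
The curves $\Sigma_E$ and $\Sigma_E-q$ then bend in opposite directions, so $\varphi''\ne0$.
By compactness, $|\varphi|+|\varphi'|+|\varphi''|\gtrsim1$ on $\Sigma_E$ and on the nearby level curves.
The integral of $|M(k+q)|$ over each of them is therefore $\mathcal{O}(\eta_0^{-1/2})$, and the coarea formula gives (2).

The first claim in (3) is $\int|M|^2\diff k=\Im m/\eta_0$.
With $e_q(k)=e(k+q)-e(k)$, we have
\[
\mu_0-\theta_0(q)=\frac12\int|M(k+q)-M(k)|^2\diff k=\frac12\int e_q(k)^2|M(k)|^2|M(k+q)|^2\diff k ,
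\]
which gives the upper bound.
The function $e_q$ has norm $\sim|q|$ in the span of $\cos k_j,\sin k_j$, $j=1,2$.
No nonzero element of this span vanishes on $\Sigma_E$: the reflections $k_j\mapsto-k_j$ eliminate the sines, and then $E\neq0$ eliminates the cosines.
Hence $|e_q|\gtrsim|q|$ on a disc of radius $\sim1$ centered on $\Sigma_E$.
The part of this disc where $|e-\Re z_0|\le\eta_0$ has area $\sim\eta_0$, and the integrand there is $\gtrsim\eta_0^{-2}\omega(q)^2$.
\end{proof}

\subsection{Gain-only equation}

The solution of $\partial_t\Theta=\Theta^2$ starting from $\Theta_0$ is $\Theta_t=\sum_{n\ge1}t^{n-1}\Theta_0^n$, with symbol $\theta_t=\theta_0/(1-t\theta_0)$.
Its kernel is even and nonnegative, with sum $\mu_t$.
The propagator
\[
U_{t,s}=1+(t-s)\Theta_t
\]
solves $\partial_tU_{t,s}=\Theta_tU_{t,s}$ and has norm $\mu_t/\mu_s$.
We also set
\[
\ell_t=\mu_t-\Theta_t,\qquad a=\frac1{2\mu_0^2}\sum_xx_1^2|M_{0x}|^2 .
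\]
Then $0\le\ell\le2\mu$ and $\partial_t\ell=2\mu\ell-\ell^2$. By Lemma~\ref{lem:free}(3), $a\sim\lambda^{-2}$.

\begin{lemma}\label{lem:theta}
The kernel $\Theta$ has short range, the symbol of $\ell$ is $\sim\mu\min\{1,R^2|q|^2\}$, and
\[
|\Theta|_2^2=\int\theta^2\diff q\prec\lambda^2\mu,\qquad \int\theta^2\omega^2\diff q\prec1,\qquad 2a\int\theta^4\diff q=\frac{\mu^3}{6\pi}+\Op(\mu_0\mu^2).
\]
\end{lemma}
\begin{proof}
The kernel $\Theta/\mu$ is the law of a symmetric random walk with steps of size $\prec R_0$, stopped after a geometric number of steps with mean $\mu/\mu_0$.
Its $k$-th moments are $\prec R^k$, so it has short range.

Since $1-t\mu_0=\mu_0/\mu$, Lemma~\ref{lem:free}(3) gives $1-t\theta_0\sim\mu_0/\mu+\omega^2$.
The claim on $\ell$ follows from $\mu-\theta=(\mu_0-\theta_0)(1-t\mu_0)^{-1}(1-t\theta_0)^{-1}$.
We also get $|\theta|\lesssim\mu(1+R^2|q|^2)^{-1}+|\theta_0|$.
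As $\int\theta_0^2\diff q=|M|_4^4\prec1$, the first two integrals are bounded as claimed.

For $R_0|q|$ small, Taylor's formula and the symmetries of the square give
\[
\frac1\theta-\frac1\mu=\frac1{\theta_0}-\frac1{\mu_0}=a|q|^2\bigl(1+\Op(R_0^2|q|^2)\bigr).
\]
Hence $\theta=(\mu^{-1}+a|q|^2)^{-1}+\Op(\mu_0)$. For the remaining $q$ this holds because both terms are $\mathcal{O}(\mu_0)$.
The error contributes $\Op(a\mu_0\mu\cdot\lambda^2\mu)$ to the last integral.
Finally, $(2\pi)^{-2}\int_{\mathbb{R}^2}(\mu^{-1}+a|q|^2)^{-4}\diff q_1\diff q_2=\mu^3/(12\pi a)$.
\end{proof}

\section{Renormalized flow}\label{sec:flow}

Let $V_t$ be a field of independent standard real Brownian motions on $\Lambda$, and from now on let
\[
G=G_t=(H_0+V_t-z_t)^{-1},\qquad T=G\circ\overline G,\qquad S=G\circ G .
\]
This process solves \eqref{eq:flow}. It starts from $M$, with $D=0$, and at time $\lambda^2$ it has the law of $(H-z)^{-1}$.
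The matrix $G$ is symmetric, so $G^*=\overline G$. Moreover
\begin{equation}\label{eq:ward}
\|G\|\lesssim\mu,\qquad (T1)_x=\Im G_{xx}/\eta_t=\mu\bigl(1+\mathcal{O}(|D_x|)\bigr).
\end{equation}
Polynomials in the entries of $G$ are bounded, and Lipschitz in $V_t$ and $z_t$, with constants polynomial in $1/\lambda$.
Their $\prec$ bounds therefore pass to moments, and hold simultaneously for all sites and times.

\begin{lemma}\label{lem:mart}
\begin{enumerate}
\item A continuous scalar martingale with $N_0=0$ and polynomially bounded quadratic variation satisfies $|N_t|^2\prec\langle N\rangle_t$.
\item Let $N_t=\sum_u\int_0^tZ^u\diff V(u)$, where the $Z^u$ are adapted $\Lambda\times\Lambda$ matrices.
If $\|\sum_uZ^{u*}Z^u\|+\|\sum_uZ^uZ^{u*}\|\prec c_s$ at time $s$, with $c_s$ deterministic, then $\|N_t\|^2\prec\int_0^tc_s\diff s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both facts are standard. For (1), write the real and imaginary parts as time changed Brownian motions.
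For (2), pass to the Hermitian dilation and stop when the bound $\lambda^{-\epsilon}c_s$ fails.
If $i+j=2p-2$, then $\tr(N^iZN^jZ)\le\tr(N^{2p-2}Z^2)$.
By It\^o's formula and induction on $p$, we get $\E\tr N_t^{2p}\le C_p|\Lambda|(\lambda^{-\epsilon}\int_0^tc_s\diff s)^p$.
Take $p$ large and use Doob's inequality.
\end{proof}

Quadratic variations will be bounded by the following inequalities.

\begin{lemma}\label{lem:holder}
For all matrices $A,B,F$ and all $p\in[1,\infty]$,
\begin{gather}
\|A\circ B\|_{\ell^p\to\ell^p}\le|A|_2|B|_2,\qquad \|(BF)_{x\cdot}\|_4^2\le\|F\|\,|F|_2\,\|B_{x\cdot}\|_2^2,\label{eq:H1}\\
\sum_{x,u}|A_{xu}|^2|(BF)_{xu}|^2\le|A|_4^2\,\|F\|\,|F|_2\,\|B\|_{\HS}^2.\label{eq:H2}
\end{gather}
If $Z^u_{xy}=A_{xu}F_{uy}B_{xy}$, then
\begin{equation}\label{eq:H3}
\Bigl\|\sum_uZ^{u*}Z^u\Bigr\|\le|A|_4^2\,\|F\|\,|F|_2\,|B|_2^2,
\end{equation}
and the same bound with $A$ and $F$ exchanged holds for $\sum_uZ^uZ^{u*}$.
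\end{lemma}
\begin{proof}
In \eqref{eq:H1}, use Schur's test and $\|f\|_4^2\le\|f\|_2\|f\|_\infty$.
The Cauchy--Schwarz inequality in $u$ then gives \eqref{eq:H2}.
This implies \eqref{eq:H3}, because $(Z^uf)_x=A_{xu}(BfF^T)_{xu}$.
\end{proof}

\section{Diffusive estimates}\label{sec:diff}

In this section we show that $D$ is small, that $T$ follows the gain-only equation, and that $G$ has short range.

\subsection{Estimates of the resolvent}

The equation $\partial_t\Theta=\Theta^2$ amplifies errors at low frequencies.
We avoid this by measuring the error relative to the Dirichlet form.
Let $\cL=\diag(T1)-T$, so that for real $f$,
\[
\langle f,\cL f\rangle=\frac12\sum_{x,y}T_{xy}(f_x-f_y)^2=\frac12\|[f,G]\|_{\HS}^2 .
\]
On functions of mean zero, define $\Xi=\ell^{-1/2}\cL\ell^{-1/2}-1$. By \eqref{eq:ward},
\begin{equation}\label{eq:TTheta}
\|T-\Theta\|\lesssim\mu\bigl(\|D\|_\infty+\|\Xi\|\bigr).
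\end{equation}

\begin{proposition}\label{prop:apriori}
Uniformly for $0\le t\le\lambda^2$,
\[
\|D\|_\infty\prec\lambda,\quad |G|_\infty\prec1,\quad |G|_4^2\prec\lambda\mu^{1/2},\quad \|\Xi\|\prec\lambda^{1/2},\quad \|S\|+\|T-\Theta\|\prec\lambda^{1/2}\mu .
\]
\end{proposition}
\begin{proof}
Stop the flow when one of the inequalities
\[
\|D\|_\infty<\lambda^{0.9},\qquad |G|_4^2<\lambda^{0.9}\mu^{1/2},\qquad \|S\|<\lambda^{0.4}\mu,\qquad\|\Xi\|<\lambda^{0.4}
\]
first fails. They hold at $t=0$ by Lemma~\ref{lem:free}.
We prove the stated bounds up to the stopping time.
As they are stronger, continuity then shows that the probability of stopping is smaller than any power of $\lambda$.
Before stopping, $|G|_2^2\lesssim\mu$ and $\|T-\Theta\|\lesssim\lambda^{0.4}\mu$.

\emph{Step 1: The $\ell^4$ norm.}
By \eqref{eq:flow} and Lemma~\ref{lem:mart}(1),
\begin{equation}\label{eq:entry}
|G_{xy}|^2\prec|M_{xy}|^2+\int_0^t(T^2)_{xy}\diff s+\Bigl(\int_0^t|(GDG)_{xy}|\diff s\Bigr)^2 .
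\end{equation}
Take the $\ell^2$ norm in $y$. Young's inequality gives
\begin{equation}\label{eq:young}
\|Tf\|_2\le\|T-\Theta\|\,\|f\|_2+|\Theta|_2\|f\|_1 .
\end{equation}
With $f$ a row of $T$, this yields $|T^2|_2\prec\lambda\mu^{3/2}$.
By \eqref{eq:H1}, $|GDG|_4\lesssim\|D\|_\infty\mu^{5/4}$.
Therefore $|G|_4^2\prec1+\lambda\mu^{1/2}+\lambda^{1.8}\mu^{1/2}\lesssim\lambda\mu^{1/2}$.
Since $(T^2)_{xy}\le|G|_4^4$ and $|GDG|_\infty\lesssim\|D\|_\infty\mu$, we also obtain $|G|_\infty\prec1$ from \eqref{eq:entry}.

\emph{Step 2: The self-interaction.}
The diagonal of \eqref{eq:flow} is
\begin{equation}\label{eq:D}
\diff D=-S\diff V+SD\diff t .
\end{equation}
Each component of the martingale has quadratic variation at most $\int|G|_4^4\diff s\prec\lambda^2$.
For fixed $p\ge2$, interpolation between $\ell^2$ and $\ell^\infty$ gives $\|S\|_{\ell^p\to\ell^p}\lesssim\lambda^{0.8/p}\mu$, and the time integral of this bound tends to zero.
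Gr\"onwall's inequality yields $\|D\|_p\prec L^{2/p}\lambda$.
As $p$ is arbitrary, $\|D\|_\infty\prec\lambda$.

\emph{Step 3: The kernel $S$.}
We have
\[
\diff S=S^2\diff t+2G\circ(GDG)\diff t-2G\circ(G\diff V\,G).
\]
The second term has norm $\prec\lambda\mu^2\diff t$ by \eqref{eq:H1}.
By \eqref{eq:H3}, Lemma~\ref{lem:mart}(2) applies to the third with $c_s=\lambda\mu_s^3$.
Thus $\|S\|\prec\lambda^{-1}+(\lambda^{0.8}+\lambda+\lambda^{1/2})\mu\lesssim\lambda^{1/2}\mu$.

\emph{Step 4: The Dirichlet form.}
We have
\begin{equation}\label{eq:T}
\diff T=T^2\diff t+2\Re\bigl(\overline G\circ(GDG)\bigr)\diff t-2\Re\bigl(\overline G\circ(G\diff V\,G)\bigr).
\end{equation}
Let $f$ be real and put $F=[f,G]$.
Writing $f_x-f_y=(f_x-f_u)-(f_y-f_u)$, we see that $T^2$ contributes to the drift of $\langle f,\cL f\rangle$ the amount
\[
\sum_{u,x}(T1)_uT_{ux}(f_x-f_u)^2-\|\cL f\|_2^2=2\mu\bigl(1+\mathcal{O}(\|D\|_\infty)\bigr)\langle f,\cL f\rangle-\|\cL f\|_2^2 .
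\]
Since $f$ commutes with $D$, the second term contributes $\Re\langle F,FDG+GDF\rangle_{\HS}$, which is $\mathcal{O}(\|D\|_\infty\mu)\langle f,\cL f\rangle$.
Comparing with $\partial_t\ell=2\mu\ell-\ell^2$, we obtain
\begin{equation}\label{eq:Xi}
\diff\Xi=-\tfrac12(\ell\Xi+\Xi\ell)\diff t-\Xi\ell\Xi\diff t+\Op(\lambda\mu)\diff t+\diff N,\qquad \diff N=\sum_uZ^u\diff V(u).
\end{equation}
The matrices $Z^u$ are real and symmetric.
If $\phi$ is a real unit vector of mean zero and $f=\ell^{-1/2}\phi$, then $\|F\|_{\HS}\le2$ and
\[
Z^u\phi=\ell^{-1/2}\psi^u,\qquad \psi^u_x=-2\Re\bigl(G_{xu}(\overline FG)_{xu}\bigr),\qquad\sum_x\psi^u_x=0 .
\]
By \eqref{eq:H2}, $\sum_u\|\psi^u\|_2^2\prec\lambda\mu^2$.
By Cauchy--Schwarz, $\sum_u\|\psi^u\|_1^2\lesssim\mu\|\overline FG\|_{\HS}^2\lesssim\mu^3$.
The symbol of $\ell^{-1}$ is $\lesssim\mu^{-1}(1+R^{-2}|q|^{-2})$, so
\[
\sum_u\|Z^u\phi\|_2^2\lesssim\sum_u\Bigl(\frac{\|\psi^u\|_2^2}{\mu}+\frac{\log L}{\mu R^2}\|\psi^u\|_1^2\Bigr)\prec\lambda\mu ,
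\]
simultaneously for all $\phi$. Hence $\|N\|\prec\lambda^{1/2}$.

The linear part of \eqref{eq:Xi} generates a contraction for the operator norm, because the $\ell_t$ commute and are nonnegative.
Duhamel's formula for $\Xi-N$ gives $\|\Xi-N\|\prec\int_0^t(\lambda^{1/2}+\lambda^{0.8}+\lambda)\mu_s\diff s\prec\lambda^{1/2}$.
We conclude with \eqref{eq:TTheta}.
\end{proof}

\subsection{Spatial decay}

\begin{proposition}\label{prop:range}
The resolvent $G$ has short range.
\end{proposition}
\begin{proof}
Fix $\epsilon\in(0,1/2)$ and set $\rho_t=\lambda^{-\epsilon}R_t$.
Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $\{|x|\le1/2\}$ and supported in $\{|x|\le1\}$.

\emph{Step 1: Tightness.}
Fix $t$, and let $f=\chi(\cdot/\rho_t)$ and $u_s=(T_sf)_0/\mu_s$ for $s\le t$.
By \eqref{eq:T} and \eqref{eq:ward},
\[
\diff u=-\mu^{-1}(T\cL f)_0\diff s+\Op(\lambda\mu)\diff s+\diff N,\qquad \diff\langle N\rangle\lesssim\mu^{-2}|G|_4^2\,|Gf\overline G|_4^2\diff s\prec\lambda\mu\diff s .
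\]
We have $\|\nabla f\|_2\lesssim1$ and $\|\nabla^2f\|_2\lesssim1/\rho_t$.
Since $\cL=\ell+\ell^{1/2}\Xi\ell^{1/2}$, it follows that
\[
|(T\cL f)_0|\le|G|_4^2\,\|\cL f\|_2\prec\lambda\mu^{1/2}\bigl(\mu R^2/\rho_t+\lambda^{1/2}\mu R\bigr)\lesssim\lambda^\epsilon\mu^2 .
\]
As $u_0-1$ is negligible, we get $u_t=1+\Op(\lambda^\epsilon)$. Together with \eqref{eq:ward}, this gives
\begin{equation}\label{eq:tight}
\sum_{|y|>\rho}T_{0y}\prec\lambda^\epsilon\mu .
\end{equation}

\emph{Step 2: A product estimate.}
Let $k\ge2$ and $\|A\|_{(k)}^2=\sum_{x,y}\langle x-y\rangle^{2k}|A_{xy}|^2$. We claim that
\begin{equation}\label{eq:para}
\|GDG\|_{(k)}\le C_k\|G\|\,\|D\|_\infty\|G\|_{(k)} .
\end{equation}
This is Bony's paraproduct argument \cite{Bony}.
Let $P_{\le j}$ multiply entries by $\chi(2^{-j}(x-y))$ if $1\le2^j\le L/10$, let it be the identity for larger $j$, and let $P_{\le-1}=0$.
Expanding the multiplier in a Fourier series writes $P_{\le j}$ as a combination of unitary conjugations, so $\|P_{\le j}G\|\lesssim\|G\|$.
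With $P_j=P_{\le j}-P_{\le j-1}$, we have $GDG=\sum_jA_j$, where
\[
A_j=(P_{\le j}G)D(P_jG)+(P_jG)D(P_{\le j-1}G).
\]
The matrix $A_j$ is supported in $\langle x-y\rangle\lesssim2^j$, and $\|A_j\|_{\HS}\lesssim\|G\|\|D\|_\infty\|P_jG\|_{\HS}$.
Cauchy--Schwarz in $j$ for each entry gives $\|\sum_jA_j\|_{(k)}^2\lesssim\sum_j4^{jk}\|A_j\|_{\HS}^2$, which proves \eqref{eq:para}.

\emph{Step 3: Moments.}
Let $\mathfrak m=\E\sum_y\langle y\rangle^{2k}T_{0y}$. By \eqref{eq:T}, \eqref{eq:para} and translation invariance,
\[
\partial_t\mathfrak m=\E\sum_{x,y}\langle x-y\rangle^{2k}T_{0x}T_{0y}+\Op(\lambda\mu\mathfrak m).
\]
We have
\[
\langle x-y\rangle^{2k}\le1.1\bigl(\langle x\rangle^{2k}+\langle y\rangle^{2k}\bigr)+C_k\rho^{2k}+C_k\langle x\rangle^{2k}\mathbf 1_{|y|>\rho}.
\]
By \eqref{eq:ward} and \eqref{eq:tight}, $\partial_t\mathfrak m\le\frac52\mu\mathfrak m+C_k\mu^2\rho^{2k}$ for small $\lambda$.
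Initially $\mathfrak m\lesssim\mu_0\rho_0^{2k}$.
Since $\mu\rho^{2k}$ is proportional to $\mu^{k+1}$ and $k+1>5/2$, we get $\mathfrak m\lesssim\mu\rho^{2k}$ at all times.
As $k$ is arbitrary, Markov's inequality shows that $T_{0y}$ is negligible for $|y|\ge\lambda^{-2\epsilon}R$.
\end{proof}

\begin{definition}
A translation covariant random field $f$ at time $t$ is \emph{local} if, for all $\epsilon>0$ and $p<\infty$, the variable $f_0$ differs by a negligible amount in $L^p$ from a function of $(V_t(x))_{|x|\le\lambda^{-\epsilon}R_t}$.
\end{definition}

Consider a field built from $G$, $\overline G$ and polynomially bounded deterministic convolutions of short range, by finitely many products, entrywise products and diagonals.
Such a field is local.
Indeed, resample the potential outside a ball of radius $\lambda^{-\epsilon}R$ to obtain $V'$ and $G'$.
By Proposition~\ref{prop:range}, the rows of $G-G'=G(V'-V)G'$ indexed by the ball of half the radius are negligible.

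\begin{lemma}\label{lem:avg}
If $f$ is local with $\E f_0=0$, and $\phi$ is deterministic and polynomially bounded, then for $p\ge2$,
\[
\Bigl\|\sum_x\phi_xf_x\Bigr\|_{L^p}\prec R\,\|\phi\|_2\,\|f_0\|_{L^p}.
\]
\end{lemma}
\begin{proof}
Replace $f_x$ by its conditional expectation given the potential within distance $\rho=\lambda^{-\epsilon}R$ of $x$.
Divide $\Lambda$ into $\mathcal{O}(\rho^2)$ classes of $3\rho$-separated sites.
Within a class the variables are independent and centered, and the Marcinkiewicz--Zygmund inequality applies.
Sum over the classes by Cauchy--Schwarz.
\end{proof}

\section{Chains and couples}\label{sec:chains}

We now turn to the products of resolvents and velocities that arise when the conductivity is differentiated.

\subsection{Chains}

\begin{definition}
A \emph{chain} of degree $j\in\{0,1,2\}$ is, up to sign, a product $A=G^{(0)}vG^{(1)}\cdots vG^{(j)}$ whose resolvent factors alternate between $G$ and $\overline G$.
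Its \emph{weight} $r_A$ is $1$, $R$ or $R^2+\lambda^{-5}$ for $j=0,1,2$.
We write $A=A'*A''$ if $A'=G^{(0)}\cdots G^{(i)}$ and $A''=G^{(i)}\cdots G^{(j)}$ for some $i$, and similarly $A=A'*A''*A'''$ for two cuts $i\le i'$.
The \emph{self-interaction} $D^A$ is the diagonal of $A$ if $j\ge1$, while $D^G=D$ and $D^{\overline G}=\overline D$.
We set
\[
Y=Gv\overline G,\qquad W=Gv\overline GvG,\qquad \beta=D^Y,\qquad h=D^W .
\]
\end{definition}

Since $\overline v=v^T=-v$, transposes and conjugates of chains are chains.
The matrix $Y$ is Hermitian, $\overline GvG=-\overline Y$, and $W$ is symmetric.
Degrees add under $*$, and $r_{A'}r_{A''}\le r_A$.
By It\^o's formula,
\begin{equation}\label{eq:chain}
\diff A=-\sum_{A=A'*A''}A'\diff V\,A''+\sum_{A=A'*A''*A'''}A'D^{A''}A'''\diff t .
\end{equation}

\begin{lemma}\label{lem:basic}
A chain $A$ of degree $j$ satisfies $\|A\|\prec\mu R^j$, $|A|_2\prec\mu^{1/2}R^j$ and $|A|_\infty\prec R^j$.
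\end{lemma}
\begin{proof}
Let $(\partial A)_{xy}=i(y-x)_1A_{xy}$. Up to negligible errors, $\partial$ is a derivation on kernels of short range, so
\begin{equation}\label{eq:deriv}
GvG=-\partial G,\qquad 2GvGvG=\partial^2G+G(\partial v)G .
\end{equation}
By Proposition~\ref{prop:range}, we may insert in $\partial^jG$ a smooth cutoff at distance $\lambda^{-\epsilon}R$.
The Fourier series argument used for $P_{\le j}$ then shows that $\partial^jG$ satisfies the three bounds with exponent $j$.
So does $G(\partial v)G$ with $j=2$, because $\mu\le R^2$.
Finally, $\overline G=G-2i\eta_tG\overline G$ gives
\[
Y=GvG-2i\eta_t(GvG)\overline G,\qquad W=GvGvG+2i\eta_t(GvG)\overline Y .
\]
The bounds for $Y$, and then for $W$, follow since $\eta_t\sim\mu^{-1}$.
\end{proof}

Set $Q=G\circ\overline Y$. The diagonal of \eqref{eq:chain} for $A=Y$ is
\begin{equation}\label{eq:dbeta}
\diff\beta=\bigl(T\beta+2\Re(QD)\bigr)\diff t-2\Re Q\diff V .
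\end{equation}
The reflection $x\mapsto-x$ preserves the law of $V$ and changes the sign of $v$.
Hence every field linear in $v$ that we consider has mean zero, and $\beta=0$ at $t=0$.
Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
\beta(t)=\int_0^tU_{t,s}\bigl(f(s)\diff s-2\Re Q_s\diff V_s\bigr),\qquad f=(T-\Theta)\beta+2\Re(QD).
\end{equation}

\begin{proposition}\label{prop:sharp}
Every chain satisfies $\|D^A\|_\infty\prec\lambda r_A$ and $|A|_4^2\prec\lambda\mu^{1/2}r_A^2$.
\end{proposition}
\begin{proof}
We argue by induction on the degree, starting from Proposition~\ref{prop:apriori}.
It suffices to prove two implications.
\begin{enumerate}
\item[(i)] If $|A|_4^2\prec\gamma\mu^{1/2}r_A^2$ with $\gamma\in\{1,\lambda\}$, then $\|D^A\|_\infty\prec(\lambda\gamma)^{1/2}r_A$.
\item[(ii)] If $\|D^A\|_\infty\prec\lambda^{1/2}r_A$, then $|A|_4^2\prec\lambda\mu^{1/2}r_A^2$.
\end{enumerate}
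Indeed, Lemma~\ref{lem:basic} gives the hypothesis of (i) with $\gamma=1$, and we apply (i), (ii), (i) in turn.

\emph{Step 1: Proof of (i) for $Y$.}
Fix $p\ge2$ and let $n_p=\sup_t\|\beta_0(t)\|_{L^p}/R_t$.
By interpolation, $\|T-\Theta\|_{\ell^p\to\ell^p}\prec\lambda^{1/p}\mu$.
By translation invariance, the field $f$ of \eqref{eq:duhamel} thus obeys $\|f_0\|_{L^p}\prec\mu R(\lambda^{1/p}n_p+\lambda)$.
It is local and centered.
Since $t-s\le1/\mu_s$, Lemma~\ref{lem:avg} gives
\[
\|(U_{t,s}f(s))_0\|_{L^p}\prec\bigl(1+R_s\mu_s^{-1}|\Theta_t|_2\bigr)\|f_0(s)\|_{L^p}\prec\frac{R_t}{R_s}\|f_0(s)\|_{L^p}.
\]
In the stochastic integral, the part $1$ of $U_{t,s}$ has quadratic variation $\lesssim\int|G|_4^2|Y|_4^2\diff s\prec\lambda\gamma R_t^2$.
The part $(t-s)\Theta_t$ has quadratic variation $\lesssim|\Theta_t|_2^2\int\mu_s^{-2}\|Q_s\|^2\diff s\prec\lambda^2R_t^2$.
Therefore $n_p\prec\lambda^{1/p}n_p+(\lambda\gamma)^{1/2}$, and the first term can be absorbed.
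As $p$ is arbitrary, (i) follows.

\emph{Step 2: Proof of (i) for $W$.}
By \eqref{eq:chain},
\begin{equation}\label{eq:dh}
\diff h=-\sum_{W=A'*A''}(A'\circ A''^T)\diff V+\sum_{W=A'*A''*A'''}(A'\circ A'''^T)D^{A''}\diff t .
\end{equation}
Initially $|h|\prec R_0^2\lesssim\lambda r_W$.
The quadratic variation is $\lesssim\int(|G|_4^2|W|_4^2+|Y|_4^4)\diff s\prec\lambda\gamma r_W^2$.
The drift term with $A''=W$ is $Sh$, and the others are $\Op(\lambda\mu r_W)$ by induction.
We conclude as in Step 2 of the proof of Proposition~\ref{prop:apriori}.

\emph{Step 3: Proof of (ii).}
Argue as for \eqref{eq:entry}, starting from \eqref{eq:chain}.
Lemma~\ref{lem:free}(1) controls the initial value.
By \eqref{eq:H1}, the rows of the drift have $\ell^4$ norm $\prec\lambda^{1/2}\mu^{5/4}r_A$.
The quadratic variation of $A_{xy}$ involves the sums $\sum_u|A'_{xu}|^2|A''_{uy}|^2$.
If $A'$ has lower degree than $A$, their $\ell^2$ norm in $y$ is at most $|A'|_4^2|A''|_2^2\prec\lambda\mu^{3/2}r_A^2$.
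If $A'=A$, then $|A''_{uy}|^2=T_{uy}$ and we use \eqref{eq:young}.
The same applies to $A^T$. Thus
\[
|A|_4^2\prec\lambda\mu^{1/2}r_A^2+\lambda^{1/2}\int_0^t\mu_s|A_s|_4^2\diff s .
\]
Two iterations, starting from $|A|_4^2\prec\mu^{1/2}r_A^2$, prove (ii).
\end{proof}

\subsection{Couples}

\begin{definition}
A \emph{couple} is an entrywise product $A\circ B$ of two chains.
Its degree is the sum of their degrees, which we require to be at most two.
\end{definition}

The couples of degree zero are $T$, $S$ and $\overline S$.
By \eqref{eq:H1}, Lemma~\ref{lem:basic} and Proposition~\ref{prop:sharp},
\begin{equation}\label{eq:size}
\|A\circ B\|\prec\mu r_Ar_B,\qquad |A\circ B|_2\prec\lambda\mu^{1/2}r_Ar_B .
\end{equation}
Like the regular couples of \cite{HSZ}, these objects satisfy a closed system with gain terms only.

\begin{lemma}\label{lem:couple}
In operator norm, and with the sum taken over $A=A'*A''$ and $B=B'*B''$,
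\[
(A\circ B)_t=(A\circ B)_0+\int_0^t\sum(A'\circ B')(A''\circ B'')\diff s+\Op(\lambda^{1/2}\mu r_Ar_B).
\]
\end{lemma}
\begin{proof}
The sum is the covariation of $A_{xy}$ and $B_{xy}$ given by \eqref{eq:chain}.
The drifts of $A$ and $B$ contribute $\Op(\lambda\mu^2r_Ar_B)\diff s$, by \eqref{eq:H1} and Proposition~\ref{prop:sharp}.
By \eqref{eq:H3}, Lemma~\ref{lem:mart}(2) applies to the martingale with $c_s=\lambda\mu^3r_A^2r_B^2$.
\end{proof}

\begin{proposition}\label{prop:deg1}
Let $P$ be a couple of degree one and let $P^\flat_t=U_{t,0}P_0$.
Then $\|P-P^\flat\|\prec\lambda^{1/2}\mu R$.
The kernel $P^\flat$ is odd and of short range, and its symbol is $\Op(\mu R_0\omega(q))$.
In particular, $\|P\|\prec\nu\mu R$.
\end{proposition}
\begin{proof}
Write $P=(G^{(0)}vG^{(1)})\circ B$.
The integrand in Lemma~\ref{lem:couple} is $(G^{(0)}\circ B)P+P(G^{(1)}\circ B)$.
Since the factors alternate, one of the two couples of degree zero is $T$, and the other is $S$ or $\overline S$.
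By Proposition~\ref{prop:apriori} and \eqref{eq:size},
\[
\|P-P^\flat\|\le\int_0^t\mu_s\|P_s-P_s^\flat\|\diff s+\Op(\lambda^{1/2}\mu R).
\]
Gr\"onwall's inequality gives the first claim, because $\exp\int_s^t\mu=\mu_t/\mu_s$.
The kernel $P_0$ is odd, has range $\prec R_0$ and has $\ell^1$ norm $\prec\mu_0R_0$.
Its symbol is therefore $\Op(\mu_0R_0\omega)$.
\end{proof}

Only one couple of degree two has to be computed, namely $C=Y\circ\overline Y$.

\begin{proposition}\label{prop:C}
We have $\tau(T^2C)=\mu^3/(6\pi)+\Op(\nu\mu^3)$.
\end{proposition}
\begin{proof}
For $C$, the integrand in Lemma~\ref{lem:couple} is $TC+CT$ plus two products $PP'$ of couples of degree one.
Let $C^\flat$ solve $\partial_tC^\flat=2\Theta C^\flat+\sum P^\flat P'^\flat$ with $C_0^\flat=C_0$. Then
\[
\|C-C^\flat\|\le2\int_0^t\mu_s\|C_s-C_s^\flat\|\diff s+\Op(\lambda^{1/2}\mu R^2).
\]
As $\mu R^2=\mu^2/\lambda^2$, Gr\"onwall's inequality loses only a logarithm, and $\|C-C^\flat\|\prec\lambda^{1/2}\mu R^2$.

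At $q=0$, the symbol of $C_0$ is $\int(\partial_1e)^2|M|^4\diff k=\sum_xx_1^2|M_{0x}|^2=2a\mu_0^2$.
The kernel $C_0$ is even and nonnegative with range $\prec R_0$, so its symbol is $2a\mu_0^2(1+\Op(\omega^2))$.
It is propagated by the square of $1+t\theta=\theta/\mu_0+\mathcal{O}(1)$.
The source terms contribute $\Op(\int_0^t(\mu_t/\mu_s)^2\mu_s^2R_0^2\omega^2\diff s)=\Op(\mu R^2\omega^2)$.
Hence the symbol of $\E C$ is
\[
2a\theta^2+\Op\bigl(\mu R^2(\nu+\omega^2)\bigr).
\]
By cyclicity of $\tau$ and Cauchy--Schwarz,
\begin{equation}\label{eq:three}
|\tau(P_1P_2P_3)|\le\E\bigl(\|P_i\|\,|P_j|_2\,|P_k|_2\bigr)\quad\text{whenever }\{i,j,k\}=\{1,2,3\}.
\end{equation}
Replacing each $T$ by $\Theta$ in $\tau(T^2C)$ therefore costs $\Op(\lambda^{1/2}\mu\cdot\lambda^2\mu R^2)=\Op(\lambda^{1/2}\mu^3)$.
The three integrals of Lemma~\ref{lem:theta} now evaluate $\tau(\Theta^2\E C)$.
\end{proof}

The parameter $a$, which carries the dependence on the model, has cancelled.
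This is the origin of the universal coefficient in \eqref{eq:WL}.

\section{Effective dynamics of the conductivity}\label{sec:eff}

In this section we follow $\sigma(t)=2\tau(v\,\Im G_t\,v\,\Im G_t)$ along the flow.
Up to a negligible error, it equals $\sigma_{\sqrt t}(z_t)$.

\subsection{Algebraic structure}

\begin{lemma}\label{lem:identity}
We have $\partial_t\sigma=-\E\beta_0^2+2\Re\E(D_0h_0)+\Op(\lambda\mu)$.
\end{lemma}
\begin{proof}
Write $\sigma=\tau(vGv\overline G)-\Re\tau(vGvG)$.
For $G_1,G_2\in\{G,\overline G\}$, equation \eqref{eq:flow} gives
\[
\partial_t\tau(vG_1vG_2)=\E\Bigl(D^{G_1}_0(G_1vG_2vG_1)_{00}+D^{G_2}_0(G_2vG_1vG_2)_{00}+(G_1vG_2)_{00}(G_2vG_1)_{00}\Bigr).
\]
For $(G_1,G_2)=(G,\overline G)$ this equals $2\Re\E(D_0h_0)-\E\beta_0^2$, because $\overline GvG=-\overline Y$.
For $G_1=G_2=G$, the identities \eqref{eq:deriv} show that $(GvG)_{00}=0$ and $2(GvGvG)_{00}=(G(\partial v)G)_{00}\prec\mu$, up to negligible errors.
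\end{proof}

The sign of the main term comes from $\overline GvG=-\overline Y$, that is, from time reversal symmetry.

\subsection{Asymptotic estimates}

We first show that the self-interactions, of sizes $\lambda$ and $\lambda R=\mu^{1/2}$, become smaller when averaged in space.

\begin{lemma}\label{lem:rough}
For $s\le t$, we have $\|(\Theta_sD(t))_0\|_{L^2}\prec\lambda^{3/2}\mu_t$ and $\|(\Theta_t\beta(t))_0\|_{L^2}\prec\nu_t\mu_t^{3/2}$.
\end{lemma}
\begin{proof}
Apply $\Theta_s$ to \eqref{eq:D} and integrate over $[0,t]$.
The drift contributes $\Op(\mu_s\int\lambda^{1/2}\mu\cdot\lambda)$, and the martingale contributes $\Op(|\Theta_s|_2(\int\lambda\mu^2)^{1/2})$.
Both are $\Op(\lambda^{3/2}\mu_t)$.

Next apply $\Theta_t$ to \eqref{eq:duhamel}, and split $Q=(Q-Q^\flat)+Q^\flat$.
The kernel $\Phi_s=\Theta_tU_{t,s}$ satisfies $|\Phi_s|_2\prec\lambda\mu_t^{3/2}/\mu_s$.
The field $(T-\Theta)\beta+2\Re((Q-Q^\flat)D)$ is local and centered, with $L^2$ norm $\prec\lambda^{3/2}\mu R$.
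By Lemma~\ref{lem:avg} and the It\^o isometry, the terms other than those of $Q^\flat$ contribute
\[
\Op\Bigl(\int_0^tR_s|\Phi_s|_2\,\lambda^{3/2}\mu_sR_s\diff s+\Bigl(\int_0^t|\Phi_s|_2^2\,\lambda\mu_s^2R_s^2\diff s\Bigr)^{1/2}\Bigr)=\Op(\lambda^{1/2}\mu_t^{3/2}).
\]
By Proposition~\ref{prop:deg1} and the second integral of Lemma~\ref{lem:theta}, $|\Phi_sQ_s^\flat|_2\prec\mu_tR_0$.
Since $Q^\flat$ is odd, we may replace $D$ by $D-\E D$ in $Q^\flat D$.
The terms of $Q^\flat$ thus contribute
\[
\Op\Bigl(\mu_tR_0\int_0^t\lambda R_s\diff s+\mu_tR_0\,t^{1/2}\Bigr)=\Op(\mu_t/\lambda),
\]
and $\mu_t/\lambda\sim\mu_t^{3/2}R_0/R_t$.
\end{proof}

For four chains of total degree two, let
\[
J(A_1,A_2,A_3,A_4)=\E\sum_y(A_1)_{0y}(A_2)_{0y}(A_3)_{0y}(A_4)_{0y}.
\]
The next lemma is a form of Wick's rule for these sums.

\begin{lemma}\label{lem:quartic}
We have $J(G,\overline G,Y,\overline Y)=\mu^2/(4\pi)+\Op(\nu\mu^2)$.
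If $A$ and $B$ both have degree one, or if $(A,B)=(G,W)$, then $J(G,G,A,B)\prec\nu\lambda^2\mu r_Ar_B$.
\end{lemma}
\begin{proof}
Let $r$ be the product of the four weights. Initially $J\prec\lambda^2\mu_0r$.
By \eqref{eq:H1} and Proposition~\ref{prop:sharp}, the rows of the drift of $A_i$ have $\ell^4$ norm $\prec\lambda\mu^{5/4}r_{A_i}$.
It\^o's formula and H\"older's inequality give
\[
\partial_tJ=\sum_{i<j}\sum\tau\bigl((A_i'\circ A_j')(A_i''\circ A_j'')(A_k\circ A_l)^T\bigr)+\Op(\lambda^{5/2}\mu^2r).
\]
Here $k,l$ are the two remaining indices, and the inner sum is over $A_i=A_i'*A_i''$ and $A_j=A_j'*A_j''$.

Call a term \emph{small} if one of its three couples is $S$, is $\overline S$, or has degree one.
By \eqref{eq:three}, \eqref{eq:size} and Propositions~\ref{prop:apriori} and~\ref{prop:deg1}, a small term is $\Op(\nu\lambda^2\mu^2r)$.

For $J(G,G,A,B)$ every term is small.
Indeed, if $A_i=A_j=G$, the first couple is $S$. Otherwise the third couple is $S$ or has degree one.

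For $J(G,\overline G,Y,\overline Y)$, the pair $(G,\overline G)$ gives $\tau(T^2C)$.
The pair $(Y,\overline Y)$ gives $\tau(TCT)+\tau(CT^2)$ and small terms.
For the other pairs the third couple has degree one.
By Proposition~\ref{prop:C}, $\partial_tJ=\mu^3/(2\pi)+\Op(\nu\mu^3)$.
Both claims follow by integration, using $\partial_t\mu=\mu^2$.
\end{proof}

\begin{proposition}\label{prop:var}
We have $\E\beta_0^2=\mu/(2\pi)+\Op(\nu\mu)$ and $\E(D_0h_0)\prec\nu\mu+\lambda^{-3}$.
\end{proposition}
\begin{proof}
We use translation invariance in the form $\E(f_0(Pg)_0)=|\Lambda|^{-1}\E\sum_xf_x(Pg)_x$, which lets us apply operator norm bounds.
By \eqref{eq:dbeta},
\[
\partial_t\E\beta_0^2=2\E\bigl(\beta_0(T\beta+2\Re(QD))_0\bigr)+2J(G,\overline G,Y,\overline Y)+2\Re J(G,G,\overline Y,\overline Y).
\]
Recall that $\beta\prec\mu^{1/2}$ and $D\prec\lambda$.
The first term is $\Op(\nu\mu^2)$, by Proposition~\ref{prop:apriori} for $T-\Theta$, Lemma~\ref{lem:rough} for $\Theta\beta$, and Proposition~\ref{prop:deg1} for $Q$.
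By Lemma~\ref{lem:quartic}, $\partial_t\E\beta_0^2=\mu^2/(2\pi)+\Op(\nu\mu^2)$, which proves the first claim.

For the second, it is enough to show that
\begin{equation}\label{eq:Dh}
\partial_t\E(D_0h_0)\prec\nu\lambda^2\mu r_W=\nu\mu(\mu+\lambda^{-3}).
\end{equation}
We use \eqref{eq:D} and \eqref{eq:dh}.
The covariation is $2J(G,G,G,W)-J(G,G,Y,Y)$, which is covered by Lemma~\ref{lem:quartic}.
The terms $\E((SD)_0h_0)$, $\E(D_0(Sh)_0)$ and $\E(D_0(P\beta)_0)$, with $P$ a couple of degree one, are covered by the bounds on $\|S\|$ and $\|P\|$.

There remain the terms $\E(D_0(PD')_0)$, where $D'\in\{D,\overline D\}$ and $P$ is a couple of degree two.
Expand $P$ by Lemma~\ref{lem:couple}.
Each product in the integrand has either two factors of degree one or a factor of degree zero.
Therefore
\[
P_t=\int_0^t(\Theta_sP'_s+P''_s\Theta_s)\diff s+\Op(\nu\mu r_W),\qquad\|P_s'\|+\|P_s''\|\prec\mu_sr_W .
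\]
In the integral, $\Theta_s$ acts directly on one of the two copies of $D(t)$.
By Lemma~\ref{lem:rough}, it contributes $\Op(\lambda^{3/2}\mu_t\cdot\lambda r_W)$.
This proves \eqref{eq:Dh}.
\end{proof}

\subsection{Weak localization law}\label{sec:proofs}

Lemma~\ref{lem:identity} and Proposition~\ref{prop:var} combine to give
\begin{equation}\label{eq:ode}
\partial_t\sigma=-\frac{\mu}{2\pi}+\Op(\nu\mu+\lambda^{-3}).
\end{equation}
By the coarea formula, $\sigma(0)=2\int(\partial_1e)^2(\Im M)^2\diff k=\pi\varrho(E)\sD(E)/\eta_0+\mathcal{O}(1)$, where $\eta_0=\eta+\pi\varrho(E)\lambda^2+\mathcal{O}(\lambda^4)$.
Integrating \eqref{eq:ode} over $[0,\lambda^2]$ yields Drude's formula:
\begin{equation}\label{eq:drude}
\sigma_\lambda(E+i\eta)=\lambda^{-2}\sD(E)+\Op(\lambda^{-1}),\qquad\lambda^K\le\eta\le\lambda^3 .
\end{equation}

We now return to $\mathbb{Z}^2$.
Let $\Gamma$ be the current--current correlation measure, which is the finite positive measure on $\mathbb{R}^2$ defined by $\tau(f(H)vg(H)v)=\int f(E_1)g(E_2)\diff\Gamma$.
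With $p_j=\Im(E_j-z)^{-1}$, we have $\sigma_\lambda(z)=2\int p_1p_2\diff\Gamma$. Hence
\begin{equation}\label{eq:smooth}
|\nabla^k\sigma_\lambda(z)|\le C_k(\Im z)^{-k}\sigma_\lambda(z).
\end{equation}
We shall combine this with the Landau--Kolmogorov inequality on a unit disc or interval,
\begin{equation}\label{eq:LK}
\|\nabla F\|_\infty\le C_k\bigl(\|F\|_\infty+\|F\|_\infty^{1-1/k}\|\nabla^kF\|_\infty^{1/k}\bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda^K\le\eta\le\lambda^{4+\kappa}$ and $t_*=\lambda^2-\lambda^{3+\kappa/2}$.
On $[t_*,\lambda^2]$ we have $\nu\lesssim\lambda^{1/2}$. Also
\[
\mu_{t_*}=\lambda^{-3-\kappa/2}(1+\mathcal{O}(\lambda)),\qquad \mu_{\lambda^2}=\pi\varrho(E)\eta^{-1}(1+\mathcal{O}(\lambda^2)).
\]
Since $\mu=\partial_t\log\mu$, integrating \eqref{eq:ode} over this interval gives, with $\lambda_*=\sqrt{t_*}$,
\begin{equation}\label{eq:late}
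\sigma_\lambda(E+i\eta)=\sigma_{\lambda_*}(z_{t_*})-\frac1{2\pi}\log\frac{\pi\varrho(E)\lambda^{3+\kappa/2}}{\eta}+\Op(\lambda^{\kappa/2}).
\end{equation}

It remains to see that the first term on the right is nearly independent of $\eta$.
Let $\zeta_*$ be the value of $z_{t_*}$ for $\eta=\lambda^5$.
Then $\Im\zeta_*\sim\lambda^{3+\kappa/2}$, and $|z_{t_*}-\zeta_*|\lesssim\lambda^{4+\kappa}$ because $m$ is Lipschitz in $z$.
Apply \eqref{eq:drude} with coupling $\lambda_*$ and a slightly larger set $I$.
It shows that $\sigma_{\lambda_*}$ is constant up to $\Op(\lambda^{-1})$ on the disc of radius $\frac12\Im\zeta_*$ around $\zeta_*$.
By \eqref{eq:smooth} and \eqref{eq:LK} with $k$ large, $|\nabla\sigma_{\lambda_*}|\prec\lambda^{-4-\kappa/2}$ on this disc.
Thus $\sigma_{\lambda_*}(z_{t_*})-\sigma_{\lambda_*}(\zeta_*)\prec\lambda^{\kappa/2}$.

Define $\sigma^*_\lambda(E)=\sigma_\lambda(E+i\lambda^5)+\frac1{2\pi}\log\lambda^{-5}$.
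Its asymptotics follow from \eqref{eq:drude}.
Subtracting from \eqref{eq:late} its instance $\eta=\lambda^5$, we get
\[
F(\log\eta)\coloneqq\sigma_\lambda(E+i\eta)-\sigma_\lambda^*(E)+\frac1{2\pi}\log\frac1\eta\prec\lambda^{\kappa/2},
\]
which implies \eqref{eq:main}.
Using this with $0.9\kappa$ and $K+1$ in place of $\kappa$ and $K$, we have $F\prec\lambda^{0.45\kappa}$ on a unit interval around $\log\eta$.
There, every derivative of $F$ is $\mathcal{O}(\lambda^{-2})$ by \eqref{eq:smooth}.
Now \eqref{eq:LK} with $k$ large gives \eqref{eq:beta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:msd}]
Let $\eta=1/(2\mathsf T)$, and let $I$ be a compact neighborhood of the support of $f$ in $(-4,4)\setminus\{0\}$.
By the spectral theorem and the convolution formula for Poisson kernels,
\[
\mathcal M_f(\mathsf T)=\int\frac{2f(E_1)}{(E_1-E_2)^2+4\eta^2}\diff\Gamma=\frac{2\mathsf T}\pi\iint f(E_1)\,p_1p_2\diff E\diff\Gamma .
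\]
We replace $f(E_1)$ by $f(E)$.
For $E\notin I$ we have $|f(E_1)-f(E)|p_1\lesssim\eta$.
For $E\in I$ and any $s>0$ we have $|f(E_1)-f(E)|p_1\lesssim sp_1+\eta/s$.
Since $\int p_2\diff E=\pi$, and by \eqref{eq:drude}, the double integral changes by $\mathcal{O}(s\lambda^{-2}+\eta/s+\eta)$.
For $s=\lambda^3$ this is $\mathcal{O}(\lambda)$. Hence
\[
\frac{\mathcal M_f(\mathsf T)}{\mathsf T}=\frac1\pi\int f(E)\,\sigma_\lambda(E+i\eta)\diff E+\mathcal{O}(\lambda),
\]
and \eqref{eq:main} completes the proof.
\end{proof}

\section*{List of symbols}

\begin{center}
\begin{tabular}{lll}
$\sigma_\lambda,\ \sD,\ \tau$ & conductivity, Drude coefficient, trace per volume & \S1\\
$m,\ z_t,\ \mu,\ R,\ \nu$ & counterterm and running parameters & \S\ref{sec:free}\\
$M,\ \Theta,\ \theta,\ U_{t,s},\ \ell$ & free resolvent and gain-only evolution & \S\ref{sec:free}\\
$\cL,\ \Xi$ & Dirichlet form and its relative error & \S\ref{sec:diff}\\
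$G,\ Y,\ W$;\quad $D,\ \beta,\ h$ & chains; their self-interactions & \S\ref{sec:chains}\\
$T,\ S,\ Q,\ C$ & couples & \S\ref{sec:flow}, \S\ref{sec:chains}
\end{tabular}
\end{center}

\end{document}
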